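\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\DD}{\mathcal D}
\newcommand{\HH}{\mathcal H}
\newcommand{\VV}{\mathcal V}
\newcommand{\YY}{\mathcal Y}
\newcommand{\mm}{\mathfrak m}
\newcommand{\cc}{\mathfrak c}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\mult}{mult}
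\def\ge{\geqslant}
\def\le{\leqslant}

\title[Finite groups of birational automorphisms]{Finite groups of birational automorphisms over fields of positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the structure theorem of Larsen and Pink from linear groups to the birational automorphism group of a smooth projective variety of any dimension in characteristic $p>0$. It follows that this group is nilpotently $p$-Jordan of class at most $2$ with exponent $3$, and neither number can be lowered. Over a finitely generated field, its finite subgroups have normal $p$-subgroups of bounded index.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In characteristic zero, finite groups of birational automorphisms are well understood up to bounded index. Those of $\PP^n$ have abelian subgroups of bounded index, by work of J.-P.\,Serre \cite{Serre}, Yu.\,Prokhorov and C.\,Shramov \cite{PS-Cr}, and C.\,Birkar \cite{Birkar}. For an arbitrary variety, A.\,Guld \cite{Guld} proved the same with nilpotent subgroups of class at most $2$. In characteristic $p$, the groups $\PSL_2(\mathbf F_{p^k})$ force the bound to depend on a $p$-Sylow subgroup, which we denote by $G_p$.

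\begin{definition}[{\cite[Definition~1.6]{Hu}, \cite[Definition~1.14]{CS}}]
A group $\Gamma$ is \emph{$p$-Jordan} with exponent $e$ if, for some constant $J$, each finite subgroup $G\subset\Gamma$ has a normal abelian subgroup whose order is coprime to $p$ and whose index is at most $J|G_p|^e$. Replacing ``abelian'' by ``nilpotent of class at most $c$'' defines \emph{nilpotently $p$-Jordan groups of class at most $c$}.
\end{definition}

Linear groups are $p$-Jordan with exponent $3$. This follows from a much more precise theorem of M.\,Larsen and R.\,Pink.

\begin{theorem}[{\cite[Theorem~0.2]{LP}}]\label{theorem:LP}
A finite subgroup $G$ of $\GL_n$ over a field of characteristic $p>0$ has normal subgroups $G_3\subset G_2\subset G_1$ such that $[G:G_1]$ is bounded in terms of $n$, the group $G_1/G_2$ is a direct product of simple groups of Lie type in characteristic $p$, the group $G_2/G_3$ is abelian of order coprime to $p$, and $G_3$ is a $p$-group.
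\end{theorem}

Birational automorphisms of surfaces were treated by Y.\,Chen and C.\,Shramov.

\begin{theorem}[{\cite[Theorems~1.6 and~1.15]{CS}}]\label{theorem:CS}
In characteristic $p>0$, the group $\Bir(\PP^2)$ is $p$-Jordan with exponent $3$ and an absolute constant $J$. For every geometrically irreducible surface $S$, the group $\Bir(S)$ is nilpotently $p$-Jordan of class at most $2$.
\end{theorem}

They later found the best $J$ for odd $p$ in \cite{CS2}. Whether the second assertion holds in higher dimensions is \cite[Question~14.2]{CS}. For $\PP^n$, see also \cite[6.1]{Serre} and \cite[Question~1.11]{Hu}.

Our aim is to prove an analog of the whole of Theorem~\ref{theorem:LP} for birational automorphisms, in all dimensions and all positive characteristics. Varieties are assumed to be geometrically integral unless stated otherwise. We say that a variety $X$ over $\Bbbk$ \emph{has a smooth model} if $X_{\bar\Bbbk}$ is birational to a smooth projective variety. This always holds when $\dim X\le 3$, see \cite{CP}.

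\begin{theorem}\label{theorem:main}
Let $X$ be a variety over a field of characteristic $p>0$ that has a smooth model. Then there is a constant $J=J(X)$ such that every finite subgroup $G\subset\Bir(X)$ has normal subgroups $G_3\subset G_2\subset G_1$ with the following properties.
\begin{itemize}
\item[(i)] One has $[G:G_1]\le J$.
\item[(ii)] The group $G_1/G_2$ is a direct product of simple groups of Lie type in characteristic $p$.
\item[(iii)] The group $G_2/G_3$ is nilpotent of class at most $2$, and its order is coprime to $p$.
\item[(iv)] The group $G_3$ is a $p$-group.
\end{itemize}
If only finitely many translations preserve the image of the smooth model in its Albanese variety, then $G_2/G_3$ can be taken abelian. For $X=\PP^n$, the constant $J$ depends only on $n$.
\end{theorem}

\begin{corollary}\label{corollary:main}
Under the same assumptions, $\Bir(X)$ is nilpotently $p$-Jordan of class at most $2$ with exponent $3$. If the above condition on the Albanese map holds, it is $p$-Jordan with exponent $3$. For $X=\PP^n$, the constant depends only on $n$.
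\end{corollary}

This contains Theorem~\ref{theorem:CS}, and answers \cite[Question~14.2]{CS} for all smooth projective varieties and all threefolds. For the product of $\PP^1$ and an elliptic curve $E$, it lowers the exponent $15$ of \cite[Lemma~13.1]{CS} to $3$. The class and the exponent are both optimal for $E\times\PP^{n-1}$, $n\ge2$, over an algebraically closed field. This is shown by Zarhin's groups \cite[Lemma~10.1]{CS} and by the groups $\PSL_2(\mathbf F_{p^k})$, respectively.

A.\,Zaitsev \cite{Zaitsev} showed that $\Bir(\PP^n)$ over a finite field is not Jordan for $n\ge3$. He also bounded the groups of birational permutations of order coprime to $p$. For the full birational automorphism group we obtain the following.

\begin{theorem}\label{theorem:fg}
Let $X$ be a variety over a finitely generated field of characteristic $p>0$ that has a smooth model. Then every finite subgroup of $\Bir(X)$ has a normal $p$-subgroup of index bounded in terms of $X$.
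\end{theorem}

\medskip
The paper is arranged as follows. Section~\ref{section:prelim} sets up the tools. In Section~\ref{section:fibrations} we construct equivariant separable fibrations of bounded degree, which replace the Minimal Model Program and boundedness of Fano varieties. In Section~\ref{section:contracted} we find a base, independent of the finite group, at which this construction stops. Section~\ref{section:tame} treats subgroups of order coprime to $p$. The main results are proved in Section~\ref{section:proof}, and Section~\ref{section:conclusion} lists what remains open.

Several ideas come from earlier work. Shrinking an invariant linear system by adjunction is classical. The passage from a gap in base loci to a fibration follows Hwang and Keum \cite{HK} and Ambro and Ito \cite{AI}, who work in characteristic zero. Lemma~\ref{lemma:adjoint} is the argument of Musta\c{t}\u{a} and Schwede \cite{MS}. The effect of inseparable base change on the canonical class was studied by Ji and Waldron \cite{JW}. Section~\ref{section:contracted} uses the action on divisorial valuations as in \cite{CC}, and the action on a N\'eron--Severi lattice as in \cite{PS-Bir}. Deducing centrality from the constancy of eigenvalues goes back to \cite{Serre} and \cite{Guld}.

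\section{Preliminaries}\label{section:prelim}

This section fixes terminology and proves three lemmas on linear systems.

Until Section~\ref{section:proof}, the field $\Bbbk$ is algebraically closed of characteristic $p>0$, the letter $q$ denotes a power of $p$, and $L$ is a finitely generated extension of $\Bbbk$ of transcendence degree $n$. All subfields of $L$ contain $\Bbbk$. A \emph{model} is a normal projective variety with function field $L$. Its prime divisors are identified with normalized valuations.

A \emph{group of symmetries} of $L$ is a group of field automorphisms that maps $\Bbbk$ to itself and has finite orbits on $L$. It has finite orbits on models and on divisorial valuations. Infinite groups of symmetries are needed only for Theorem~\ref{theorem:fg}.

\medskip
\textbf{Divisors.}
For Weil $\mathbb Q$-divisors on a model $Y$, write $D\le D'$ if $D'-D$ is $\mathbb Q$-linearly equivalent to an effective one. We regard $H^0(D)$ as a subspace of $L$. A \emph{linear system} is a non-zero finite-dimensional subspace $V\subset L$. Set $w(V)=\min_{f\in V}w(f)$ and $[V]=-\sum_w w(V)w$, so that $[V]\ge0$. An integral divisor is \emph{separating} if it defines a generically finite separable map.

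Let $\pi\colon Y'\to Y$ be the normalization in a purely inseparable extension of degree $\rho$. We identify $\mathbb Q$-divisors on $Y$ and $Y'$ via $\pi^*$. For an integral divisor $D$ on $Y'$ one has
\begin{equation}\label{eq:c1}
c_1\big(\pi_*\OO(D)\big)\sim_{\mathbb Q}\rho\Big(D+\tfrac12(K_Y-K_{Y'})\Big).
\end{equation}
Indeed, $c_1(\pi_*\OO(D))=c_1(\pi_*\OO)+\rho D$, and $\pi_*\omega_{Y'}=\mathcal Hom(\pi_*\OO,\omega_Y)$.

\medskip
\textbf{Weights.}
A \emph{weight} on $L$ is a non-negative function $\alpha$ on divisorial valuations, supported on the prime divisors of some model $Y$, such that $\sum\alpha(w)w(f)=0$ for all $f\in L^*$. It defines a degree $\alpha(D)$ of divisor classes on $Y$. The number $\alpha(K)=\alpha(K_Y)$ does not depend on $Y$. A non-zero element that is integral at all valuations in the support of $\alpha$ is a unit at all of them. Hence these integral elements form a field $Z_\alpha$, which is algebraically closed in $L$.

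A subspace $B$ of $L^{1/q}$, or of a Frobenius pull-back $F^{e*}\Omega_L$, determines a saturated subsheaf of $\OO_Y^{1/q}$ or $F^{e*}\Omega_Y$ on the smooth locus of $Y$. Let $\deg_\alpha B$ be the degree of its first Chern class. We call $\alpha$ \emph{good} if $\deg_\alpha B\le0$ for all $B\subset F^{e*}\Omega_L$ and all $e\ge0$.

Restricting valuations to a subfield $Z$, and counting them with their ramification indices, gives a weight $\alpha|_Z$ with $Z_{\alpha|_Z}=Z\cap Z_\alpha$. Suppose that $L/Z$ is separable and that $B$ is a subspace of $Z^{1/q}$ or $F^{e*}\Omega_Z$. Then $B\otimes_ZL$ embeds into the corresponding space for $L$. Integral elements remain integral, so
\begin{equation}\label{eq:restriction}
\deg_{\alpha|_Z}B\le\deg_\alpha(B\otimes_ZL).
\end{equation}
In particular, $\alpha|_Z$ is good if $\alpha$ is.

\medskip
\textbf{Derivatives.}
The next lemma is a version of Eisenstein's theorem on algebraic power series.

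\begin{lemma}\label{lemma:derivatives}
Let $D$ be an effective divisor on $Y$, and let $\xi_1,\ldots,\xi_n\in H^0(D)$ be a separating transcendence basis, with Hasse derivatives $\partial^a$. Put $K_Y=\operatorname{div}(d\xi_1\wedge\ldots\wedge d\xi_n)$. Then $E=K_Y+2nD$ is effective, and $\partial^aH^0(mD)\subset H^0(mD+2|a|E)$.
\end{lemma}

\begin{proof}
Let $\OO$ be the local ring of a prime divisor, and let $\pi\in\OO$ be an equation of $D$. Take the Taylor expansion in \'etale coordinates on $\OO$, and multiply the increments by $\pi$. This gives a homomorphism $T\colon L\to L[[y_1,\ldots,y_n]]$ with $T\OO\subset\OO[[y]]$ and $T\pi\in\pi\OO[[y]]^*$. The series $h_i=\pi(T\xi_i-\xi_i)$ lie in $\OO[[y]]$. Their Jacobian determinant $\Delta$ at $y=0$ is an equation of $E$, so $E$ is effective.

The system $h(y)=\Delta^2s$ has a solution $y(s)\in\OO[[s]]^n$ without constant term. To see this, substitute $y=\Delta y'$ and multiply by the adjugate of the Jacobian matrix. For $f\in\pi^{-m}\OO$ we get
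$$
\sum_a\partial^af\cdot(\Delta^2s/\pi)^a=(Tf)(y(s))\in\pi^{-m}\OO[[s]],
$$
which gives the required bound on poles.
\end{proof}

\medskip
\textbf{Adjoint divisors.}
Fix an algebraically closed field $U$ of infinite transcendence degree over $\Bbbk$, and put $\YY=\Spec(L\otimes_\Bbbk U)$. By a \emph{point} we mean a $U$-point of $\YY$, that is, a point of $Y_U$ that is generic over $\Bbbk$. Points are dense in every closed subset of $\YY$, and $\Aut(U/\Bbbk)$ permutes them transitively. Elements of $L^*$ are units on $\YY$.

For a point $x$ and $t>0$, let $B_t(D,x)\subset\YY$ be the common zero locus of all $s\in H^0(mD)\otimes U$, $m\ge1$, with $\mult_xs\ge tm$. It grows with $t$, and any sufficiently divisible $m$ suffices to cut it out. Its dimension $b_t(D)$ at $x$ does not depend on $x$. If $D\le cD'$, then $B_t(D',x)\subset B_{ct}(D,x)$. If $D$ is separating, then $b_1(D)=0$.

\begin{lemma}\label{lemma:interpolation}
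Let $D$ be a big divisor, and let $\OO_S$ be the semilocal ring of a finite set of points. Let $\cc\subset\OO_S$ be an ideal of finite colength generated by elements of $H^0(mD)\otimes U$. Then there is $j_0$ such that $H^0(lD)\otimes U\to\OO_S/\cc^j$ is surjective whenever $l\ge jm+j_0$.
\end{lemma}

\begin{proof}
Choose a linear system $E\subset L$ that spans $\OO_S/\cc$ over $U$, and a non-zero $s_0\in H^0(mD)$. The products of $Es_0^{j-i}$ with $i$ generators of $\cc$ span $\cc^i/\cc^{i+1}$. So $E\cdot H^0(mD)^j$ spans $\OO_S/\cc^j$. Since $D$ is big, for every large $l'$ there is $f\in L^*$ with $fE\subset H^0(l'D)$.
\end{proof}

We will use the trace of Frobenius $\operatorname{Tr}\colon H^0(K_Y+qD)\to H^0(K_Y+D)$ on $Y_U$. It comes from a $q^{-1}$-linear map of the canonical sheaf, which is surjective at smooth points. Denote Frobenius powers of ideals by $[q]$. At a point one has $\mm^{(n+i-1)q}\subset(\mm^i)^{[q]}$.

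\begin{lemma}[cf. \cite{MS}]\label{lemma:adjoint}
If $D$ is a big integral divisor with $b_{n+2}(D)=0$, then $K_Y+D$ is separating.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lemma:interpolation} with $\cc\subset\mm_x^{(n+2)m}$. Since $|K_Y+lD|\ne\varnothing$ for some $l$, the divisor $K_Y+qD$ generates jets modulo $\mm_x^{(n+1)q}$ for large $q$. Taking traces shows that $K_Y+D$ generates jets modulo $\mm_x^2$.
\end{proof}

\section{Fibrations of bounded degree}\label{section:fibrations}

Here we show that a good weight of negative canonical degree gives an equivariant separable fibration with bounded fibers.

\begin{definition}
Let $G$ be a group of symmetries of $L$, and let $Z$ be a $G$-stable subfield. The extension $L/Z$ is a \emph{$G$-step of degree at most $c$} if there is a $Z$-subspace $V\subset L$ containing $1$ such that:
\begin{itemize}
\item $\dim_ZV$, $[L:Z(V)]$, and the degree of the integral projective $Z$-scheme defined by $V$ are at most $c$;
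\item there are $u_g\in L^*$ with $gV=u_gV$ and $u_{gh}\in Z^*u_g\,g(u_h)$.
\end{itemize}
\end{definition}

Thus $G$ acts on this scheme by semilinear projective transformations. The condition on $u_{gh}$ is automatic when $Z$ is algebraically closed in $L$.

\begin{proposition}\label{proposition:step}
There is a constant $c(n)$, independent of $p$ and $\Bbbk$, with the following property. Let $G$ be a group of symmetries of $L$, and let $\alpha$ be a good $G$-invariant weight with $\alpha(K)<0$. Then there is a $G$-stable subfield $Z\ne L$, containing $Z_\alpha$ and algebraically closed in $L$, such that $L/Z$ is a separable $G$-step of degree at most $c(n)$.
\end{proposition}

\begin{proof}
Otherwise choose a counterexample for each $c=1,2,\ldots$, and fix a non-principal ultrafilter on the indices. All objects below are sequences. Assertions, bounds and limits are understood along the ultrafilter. We write $D\lesssim D'$ if $D\le aD'$ for some bounded $a>0$.

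\smallskip
\emph{Step 1: choice of a divisor.}
Take a $G$-stable model $Y$ that carries $\alpha$. Consider separating divisors $D\ge K_Y$ with $G$-invariant class. Choose one for which $\alpha(D)$ exceeds the infimum by less than $|\alpha(K)|$.

Call an integral divisor $N$ \emph{permitted} if its class is $G$-invariant and $\alpha(N)\le0$. Call an integral divisor $H$ \emph{admissible} if its class is $G$-invariant, $|H-K_Y-(2n+1)D|\ne\varnothing$, and $H\lesssim D+N$ for some permitted $N$. For instance, $K_Y+(2n+1)D$ is admissible. By Lemma~\ref{lemma:derivatives}, an admissible $H$ is separating, and $|H-K_Y|\ne\varnothing$.

Let $r(H)$ be the largest limit value of $b_t(H)$ for constant $t$. Then $b_{t_1}(H)=b_{t_2}(H)=r(H)$ for some constant $t_1$ and some $t_2\to\infty$. Fix an admissible $H$ with the smallest $r=r(H)$. If $r=0$, then $D+N$ is big and $b_{n+2}(D+N)=0$. By Lemma~\ref{lemma:adjoint}, the divisor $K_Y+D+N$ then contradicts the choice of $D$. Hence $r>0$.

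\smallskip
\emph{Step 2: the fibration.}
Put $R_m=H^0(mH)$ and $B_t(x)=B_t(H,x)$. We may assume that $R_1$ contains $1$ and a separating transcendence basis $\xi$. By Lemma~\ref{lemma:derivatives}, the operator $\partial^a$, followed by multiplication by an element of $L^*$, maps $R_m$ to $R_{m+(4n+2)|a|}$. Set
$$
\sigma(\theta)=t_1+\theta\big(1+(4n+2)t_1\big).
$$
If $s\in R_m\otimes U$ and $\mult_xs\ge\sigma(\theta)m$, then all $\partial^as$ with $|a|\le\theta m$ vanish on $B_{t_1}(x)$. Therefore
\begin{equation}\label{eq:propagation}
\mult_xs\ge\sigma(\theta)m\quad\Longrightarrow\quad\mult_ys\ge\theta m\ \text{ for all }y\in B_{t_1}(x).
\end{equation}
In particular, $B_{t_1}(y)\subset B_{t_2}(x)$ for such $y$.

Let $W\ni x$ be an $r$-dimensional component of $B_{t_1}(x)$. It is also a component of $B_{t_2}(x)$. So for general $y\in W$, it is the only component of $B_{t_1}(y)$ through $y$. By homogeneity, every point $y$ lies on a unique component $W_y$ of $B_{t_1}(y)$.

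Let $U_0\supset\Bbbk$ be the field of definition of $W$. Automorphisms of $U/\Bbbk$ that fix $x$ preserve $W$, so $U_0$ lies in the perfect closure of $x(L)$. An automorphism that takes $x$ to a generic point $y$ of $W$ also preserves $W$, since $W_y=W$. Hence $x$ is generic on $W$ over $U_0$. It follows that the elements of $L$ that are constant on $W$ form a field $Z$ of transcendence degree $n-r$, and
$$
W=\Spec(L\otimes_ZU)_{\mathrm{red}}.
$$
The field $Z$ is algebraically closed in $L$. It does not depend on $x$, so it is $G$-stable. For bounded $m$, the restriction of $R_m\otimes U$ to $W$ has bounded dimension, because sections with $\mult_x\ge t_1m$ vanish on $W$.

\smallskip
\emph{Step 3: degrees on $W$.}
For linear systems $\Pi_1,\ldots,\Pi_r$ on $W$, let $(\Pi_1\cdots\Pi_r)$ be the intersection number of their moving parts on a projective model that resolves them. We claim that for $\Pi_i\subset L$ and rational $\lambda_i>0$,
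\begin{equation}\label{eq:degree}
\lambda_i[\Pi_i]\le H\text{ for all }i\quad\Longrightarrow\quad
\lambda_1\cdots\lambda_r(\Pi_1\cdots\Pi_r)\le(2\sigma(1))^n.
\end{equation}

Passing to powers, assume that $\Pi_i\subset R_m$ and $\lambda_i=1/m$. We may also assume that $B_{t_2}(x)$ is cut out by the space $\Sigma$ of all $s\in R_m\otimes U$ with $\mult_xs\ge t_2m$. Generic elements $g_i\in\Pi_i\otimes U$ cut on $W$ a scheme of length $\delta=(\Pi_1\cdots\Pi_r)$, supported on a finite set $S$ of generic points of $W$.

Let $I$ be the ideal of $W$. By \eqref{eq:propagation} we have $\Sigma\subset I^m\OO_S$. Lemma~\ref{lemma:interpolation} for $\cc=(\Sigma,g_1,\ldots,g_r)$ gives a surjection
$$
R_l\otimes U\to\OO_S/\big(I^{jm}+(g_1,\ldots,g_r)^j\big),\qquad l=2jm+j_0.
$$
Since $W$ is smooth at $S$, the target has length $\delta\binom{jm+n-r-1}{n-r}\binom{j+r-1}{r}$. By \eqref{eq:propagation}, the kernel contains all sections with $\mult_x\ge\sigma(1)l$. Comparing dimensions as $j\to\infty$ gives $\delta\le(2\sigma(1))^nm^r$, which proves \eqref{eq:degree}.

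Put $\deg\Pi=(\Pi\cdot R_1\cdots R_1)$. This degree is monotone and additive in products. It is a positive integer unless $\Pi$ defines a constant map on $W$.

\smallskip
\emph{Step 4: minimality of $r$.}
We claim the following.
\begin{itemize}
\item[$(*)$] If $N$ is permitted, $\Pi\subset L$, and $0\le\lambda[\Pi]\le N+\eta H$ with $\lambda>0$ and $\eta\to0$, then $\lambda\deg\Pi$ is bounded.
\end{itemize}
Put $H'=H+\big(K_Y+(n+3)H+N\big)$. Lemma~\ref{lemma:adjoint} gives $|H'-H|\ne\varnothing$. Write $H\le a(D+N')$, where $N'$ is permitted and $a\ge1$ is bounded. Since $H'\le(n+5)H+N$ and $N\ge-\eta H$, we get
$$
H'\le a(n+6)(D+N'+N).
$$
So $H'$ is admissible. We have $B_t(H',x)\subset B_t(H,x)$, and $r$ is minimal, so Step~2 applied to $H'$ gives the same $W$. Now $(*)$ follows from \eqref{eq:degree} for $H'$, because $\lambda[\Pi]\le H'$ and $[R_1]\le H'$.

Apply $(*)$ to a $G$-stable linear system $\Pi\ni1$ that generates $Z_\alpha$, with $N=\lambda[\Pi]$ and integers $\lambda\to\infty$. We get $\deg\Pi=0$, so $Z_\alpha\subset Z$.

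If $L/Z$ is separable, then Steps~2 and~3 show that $V=ZR_1$ makes it a $G$-step of bounded degree. This contradicts the choice of the sequence. So $L/Z$ is inseparable, and we will derive a contradiction with $(*)$.

\smallskip
\emph{Step 5: a linear system on the base.}
Put $Z^{(i)}=Z^{1/p^i}$ and $L^{(i)}=LZ^{(i)}$. The field $Z^{(i)}$ is algebraically closed in $L^{(i)}\subset L^{1/p^i}$. Let $e\ge1$ be the least integer for which $L^{(e)}/Z^{(e)}$ is separable. Choose separating transcendence bases $\tau\subset\xi$ of $L^{(e)}/Z^{(e)}$ and $z$ of $Z^{(e)}/\Bbbk$. Fix integers $\theta\to\infty$ with $\sigma(\theta)\le t_2$.

Let $\Sigma'\subset R_{n+3}\otimes U$ be the space of sections vanishing to order at least $\theta-n$ along $W$. It has no base points outside $B_{t_2}(x)$. Indeed, for $y\notin B_{t_2}(x)$ choose $s\in\Sigma$ with $s(y)\ne0$. For large $q$, the form
$$
\operatorname{Tr}\Big(s^{\lceil q/m\rceil}\prod_i\big(\xi_i-\xi_i(y)\big)^{q-1}d\xi\Big)
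$$
is a section of $K_Y+(n+2)H$ that does not vanish at $y$. By \eqref{eq:propagation}, it vanishes to order at least $\theta-n$ along $W$. Multiplying it by a section of $H-K_Y$ gives an element of $\Sigma'$.

Choose a $Z^{(e)}$-basis $f_1,\ldots,f_l\in R_{n+3}$ of $Z^{(e)}R_{n+3}$. The $f_i$ are linearly independent on $W$, so $l$ is bounded. A non-zero combination of them has multiplicity at most $\deg R_{n+3}$ at a generic point of $W$. Hence some Wronskian $\Delta=\det(\partial_\tau^{a_j}f_i)$ with bounded $|a_j|$ is non-zero. Let $M\subset Z^{(e)}$ be the $\Bbbk$-span of the elements
$$
\det(\partial_\tau^{a_j}u_i)/\Delta,\qquad u_1,\ldots,u_l\in R_{n+3}.
$$
It contains $1$, as well as the coordinates of each $u\in R_{n+3}$ in the basis $f_i$.

Let $\OO$ be the local ring of $L^{(e)}\otimes U$ at the generic point of $W$, and let $\OO_0$ be the local ring of $Z^{(e)}\otimes U$ below it. Let $\cc\subset\OO_0$ be the ideal generated by the coordinates of the elements of $\Sigma'$. The Leibniz rule gives $\cc\subset I^{\theta'}\OO$, where $\theta'=\theta-n-\max|a_j|\to\infty$. Also $\cc\OO\supset\Sigma'$, and $\OO$ is faithfully flat over $\OO_0$, so $\cc$ has finite colength. As in Lemma~\ref{lemma:interpolation}, there is a linear system $E\subset Z^{(e)}$ such that $EM^j$ spans $\OO_0/\cc^j$ for all $j$.

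\smallskip
\emph{Step 6: a determinant.}
Put $\eta=2n/\theta'$. For each index choose $q$ very large, and set
$$
Z'=(Z^{(e)})^{1/q},\quad L'=LZ',\quad\rho=[L':L],\quad j=\lceil nq/\theta'\rceil,\quad\Lambda=(EM^j)^{1/q}.
$$
Let $Y'$ be the normalization of $Y$ in $L'$, and let $A=[\langle1,z^{1/q}\rangle]$. Since $q$ is large, $A\le\eta H$ and $[\Lambda]\le\eta([M]+H)$. Apply Lemma~\ref{lemma:derivatives} on $Y'$ to the divisor $H+A$ and the basis $(\tau,z^{1/q})$. It gives
\begin{equation}\label{eq:M}
K_{Y'}+4nH\ge0,\qquad[M]\lesssim K_{Y'}+(4n+1)H.
\end{equation}

We have $\cc^j\subset I^{[q]}\OO$. Taking $q$-th roots shows that $\Lambda$ and $Z'$ have the same $U$-span in $L'\otimes_LU(W)$. Let $\Pi\subset\det_LL'\cong L$ be spanned by the wedge products of $\rho$ elements of $\Lambda$. Then $\Pi\ne0$, and its $U$-span on $W$ contains the wedge product of any $\rho$ elements of $Z'$. By \eqref{eq:c1},
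$$
0\le\tfrac2\rho[\Pi]\le2\eta([M]+H)+K_Y-K_{Y'}.
$$
Thus $K_{Y'}\le2\eta[M]+2H$. Substituting this into \eqref{eq:M} and using $\eta\to0$, we get $[M]\lesssim H$. Therefore
\begin{equation}\label{eq:Pi}
\tfrac2\rho[\Pi]\le K_Y-K_{Y'}+\eta'H,\qquad\eta'\to0.
\end{equation}
By \eqref{eq:M} and \eqref{eq:degree}, the ratio $\deg\Pi/\rho$ is bounded.

On the other hand, we claim that
\begin{equation}\label{eq:lower}
\tfrac2\rho\deg\Pi\ge e(p-1).
\end{equation}
For each extension $L^{(i+1)}/L^{(i)}$ between $L$ and $L'$, choose a $p$-basis $\zeta\subset Z^{(i+1)}$. The monomials in $\zeta$ with exponents less than $p$ form a linear basis, say of size $\rho_i$. The products of these bases form a basis of $L'/L$ contained in $Z'$.

Replace $\zeta$ by another such $p$-basis, with Jacobian determinant $J_i$ relative to $\zeta$. This multiplies the wedge product of the monomials by $J_i^{\rho_i(p-1)/2}$. Indeed, after extension of scalars to $L^{(i+1)}$ our extension becomes a truncated polynomial ring, and the substitution acts on its associated graded ring through the Jacobian matrix. Taking norms, we see that the wedge product of the basis of $L'/L$ is multiplied by $J_i^{\rho(p-1)/2}$.

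For $i<e$ one can choose $J_i\notin Z^{(i+1)}$. Otherwise the derivations $\partial/\partial\zeta_k$ preserve $Z^{(i+1)}$. Then the coordinates of the elements of $Z^{(i+1)}$ in the monomial basis lie in $Z^{(i+1)}\cap L^{(i)}=Z^{(i)}$, and $L^{(i)}/Z^{(i)}$ is separable by Mac~Lane's criterion.

Such a $J_i$ is non-constant on $W$. Up to a common factor, the span of $\Pi$ on $W$ contains the product of the $e$ pencils $\langle1,J_i^{\rho(p-1)/2}\rangle$. This proves \eqref{eq:lower}. In particular, $p^e$ is bounded.

\smallskip
\emph{Step 7: the contradiction.}
Let $B$ be the kernel of the surjection $\Omega_L\otimes L^{(e)}\to\Omega_{L^{(e)}/Z^{(e)}}$. It generates a $G$-stable subspace of $\Omega_L\otimes L^{1/p^e}\cong F^{e*}\Omega_L$. Since $\alpha$ is good, the first Chern class $N$ of this subspace is permitted.

On $Y'$, the quotient of the pull-back of $\Omega_Y$ by the saturation of $B$ has first Chern class $K_Y-N/p^e$. Wedging with the differentials of $z^{1/q}$ gives, in codimension one, a non-zero map from its determinant to $\omega_{Y'}(2nA)$. Hence $K_Y-K_{Y'}\le N/p^e+2nA$. Now \eqref{eq:Pi} yields
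$$
\tfrac{2p^e}\rho[\Pi]\le N+\eta''H,\qquad\eta''\to0.
$$
Multiply by integers $k\to\infty$ chosen so that $k\eta''\to0$. In view of \eqref{eq:lower}, the result contradicts $(*)$.
\end{proof}

\section{Contracted divisors}\label{section:contracted}

In this section we build good weights from the divisors contracted by birational automorphisms. This is the only place where a smooth model is essential.

Let $X$ be a smooth model of $L$, and let $\Gamma$ be the group of all automorphisms of $L$ that map $\Bbbk$ onto itself. Let $L_0$ be the function field of the image of $X$ in $\Alb(X)$, and let $L_1$ be its algebraic closure in $L$. Both fields are $\Gamma$-stable.

Each $g\in\Gamma$ gives a smooth model $M=gX$. Denote its set of prime divisors by $\DD(M)$, and put $\VV=\bigcup_g\DD(gX)$. A \emph{pair} $(v,M)$ consists of such a model and a valuation $v\in\VV\setminus\DD(M)$. For a function $\varphi$ on $\VV$ with finite support on each $\DD(M)$, set
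$$
\delta_{v,M}(\varphi)=\varphi(v)-\sum_{w\in\DD(M)}v(w)\varphi(w).
$$
Here $v(w)\ge0$ is the value of $v$ on a local equation of $w$ at the center of $v$. For a linear system $V$, put $\varphi_V(w)=w(V)$. Then $\delta_{v,M}(\varphi_V)\ge0$, with equality if the moving part of $V$ has no base point at that center.

Let $\HH$ be the group of functions $v\mapsto v(u)+v(\Theta)$, where $u\in L^*$, and $\Theta$ is an algebraically trivial divisor on $\Alb(X)$ whose support does not contain the image of $X$. This group is $\Gamma$-stable and is killed by every $\delta_{v,M}$. Restriction to $\DD(X)$ identifies it with the group of algebraically trivial divisors on $X$.

A \emph{cycle} is a finite sum $\alpha=-\sum c_i\delta_{v_i,M_i}$, with $c_i>0$, in which the coefficient $\alpha(w)$ of each $\varphi(w)$ is non-negative. The empty sum is allowed. Every cycle is a weight. Since $Z_{\alpha+\alpha'}=Z_\alpha\cap Z_{\alpha'}$, and these fields are algebraically closed in $L$, there is a smallest field $Z$ among the $Z_\alpha$. It is $\Gamma$-stable. It contains $L_1$, because the Albanese map is regular on every $gX$.

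\begin{lemma}\label{lemma:cycles}
Every cycle $\alpha$ is good. If $L/Z'$ is separable and $Z'\not\subset Z_\alpha$, then $\alpha|_{Z'}(K)<0$.
\end{lemma}

\begin{proof}
Let $B$ be a subspace of $E=F^{e*}\Omega_L$ or $E=L^{1/q}$. Choose a non-zero $\beta\in\det B\subset\bigwedge^bE$, and let $\varphi(w)$ be its order at $w$. Let $(R,\mm)$ be the local ring of the center of $v$ on $M$, for a pair $(v,M)$ that occurs in $\alpha$.

The ring $R$ is regular, so the natural $R$-lattice in $E$ is free. It is contained in the natural $\OO_v$-lattice. Write $\beta=f\beta_0$, where $\beta_0$ has coprime coordinates in $R$. Then $\delta_{v,M}(\varphi)$ is the order of $\beta_0$ at $v$, which is non-negative. Thus $\deg_\alpha B\le0$.

Now suppose that $\alpha|_{Z'}(K)\ge0$, and take $B=L(Z')^{1/q}$. By \eqref{eq:c1} and \eqref{eq:restriction} we have $\deg_\alpha B\ge0$. So for every pair in $\alpha$, the order of $\beta_0$ at $v$ is zero. Hence $R'=B\cap R^{1/q}$ is a free direct summand of $R^{1/q}$, and $R'\otimes_R\OO_v=B\cap\OO_v^{1/q}$. The latter is a discrete valuation ring. So all ideals of the local ring $R'/\mm R'$ become principal after a field extension, and therefore they are principal.

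Suppose that some $z\in Z'$ equals $f/g$ with coprime $f,g\in\mm$. Complete $f,g$ to a system of parameters $(f,g,h)$ of $R$, and let $l$ be its colength. The ring $R'/(f,g,h)$ has a filtration with $l$ quotients $R'/\mm R'$. So each of its ideals has at most $l$ generators.

However, $R'$ contains the elements $f^{a/q}g^{1-a/q}$ for $0<a<q$. None of them lies in the ideal generated by the others and $(f,g,h)$, because $f^{1/q},g^{1/q},h$ is a regular sequence in $R^{1/q}$. Thus $q-1\le l$ for all $q$, which is absurd.

Hence for every $z\in Z'$ the system $V=\langle1,z\rangle$ has $\delta_{v,M}(\varphi_V)=0$ for all pairs in $\alpha$. So $\alpha([V])=0$, that is, $z\in Z_\alpha$.
\end{proof}

\begin{lemma}\label{lemma:base}
The group $\Gamma$ acts on a finitely generated abelian group in such a way that $Z/L_1$ is a $\Gamma_0$-step for the kernel $\Gamma_0$ of the action.
\end{lemma}

\begin{proof}
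Let $\mathcal S$ be the set of all $v\in\VV$ for which some pair $(v,M_v)$ occurs in no cycle. It is $\Gamma$-stable. For $v\in S=\mathcal S\cap\DD(X)$, write
$$
\Delta_v(\varphi)=\delta_{v,M_v}(\varphi)+\sum_{u\in\DD(M_v)\setminus\DD(X)}v(u)\delta_{u,X}(\varphi)
=\varphi(v)-\sum_{w\in\DD(X)}P_{vw}\varphi(w).
$$
The $P_{vw}$ are non-negative integers. For $v,w\in S$, draw an arrow $v\to w$ if $P_{vw}>0$. This graph has no closed oriented paths: the sum of the $-\Delta_v$ along such a path would be a cycle containing the pairs $(v,M_v)$.

Suppose that $\eta\in\HH$ vanishes on $\DD(X)\setminus S$. Since $\Delta_v(\eta)=0$, every vertex in the finite support of $\eta$ on $X$ has an arrow into this support. Hence $\eta=0$. So the divisors in $S$ are independent in $\NS(X)$, and $S$ is finite.

Choose a linear system $V\ni1$ that generates $Z$. Each $\varphi_{gV}$ vanishes on the support of every cycle, so it is killed by all pairs that occur in cycles. Therefore, on $\VV\setminus\mathcal S$ it is the pull-back of a divisor on $X$. The restrictions of the $\varphi_{gV}$ to $\VV\setminus\mathcal S$, taken modulo $\HH$, thus generate a subquotient of $\NS(X)$. The group $\Gamma$ acts on it. Let $\Gamma_0$ be the kernel.

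For $g\in\Gamma_0$, there is a unique $\eta_g\in\HH$ such that $\psi_g=\varphi_{gV}-\eta_g$ equals $\varphi_V$ outside $\mathcal S$. Uniqueness gives $\eta_{gh}=\eta_g+g\eta_h$. Also $\Delta_v(\psi_g)\ge0$ for $v\in S$. Induction along the finite graph shows that $\psi_g$ is bounded below on $S$, uniformly in $g$.

Write $\eta_g(v)=v(u_g)+v(\Theta_g)$. The generic fiber of $X$ over $L_0$ is normal and projective, so $u_g$ is determined up to $L_1^*$. By the previous paragraph, the systems $u_g^{-1}gV$ have uniformly bounded poles on this fiber. Hence
$$
V'=\sum_{g\in\Gamma_0}L_1\cdot u_g^{-1}gV
$$
is finite-dimensional over $L_1$, and $gV'=u_gV'$.

It remains to check that $u_g\in Z$, for then $Z=L_1(V')$. Let $w$ lie in the support of a cycle $\alpha$. Then $\alpha-\alpha(w)\delta_{w,M}$ is a cycle for every pair $(w,M)$, so $w\notin\mathcal S$. As $w$ is trivial on $Z\supset L_0$, we get $w(u_g)=\eta_g(w)=0$.
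\end{proof}

\begin{corollary}\label{corollary:tower}
There is a constant $c=c(X)$ such that every group of symmetries of $L$ has a subgroup $G$ of index at most $c$ with a tower
$$
L_0\subset L_1\subset\ldots\subset L_s=L,\qquad s\le n+2,
$$
of $G$-steps of degree at most $c$. For $X=\PP^n$, the constant depends only on $n$.
\end{corollary}

\begin{proof}
A group of symmetries has finite image in $\Gamma/\Gamma_0$. By Minkowski's theorem this image has bounded order. So we may assume that $G\subset\Gamma_0$, and put $L_2=Z$.

Sum the $G$-translates of a cycle whose field is $Z$. This gives a $G$-invariant cycle $\alpha$ with $Z_\alpha=Z$. By Lemma~\ref{lemma:cycles} and \eqref{eq:restriction}, we can apply Proposition~\ref{proposition:step} to $L$, then to the resulting subfield, and so on until we reach $Z$.

For $\PP^n$, use instead the sum $\alpha$ of the $G$-translates of the weight given by the degree of hypersurfaces. Here $Z_\alpha=\Bbbk$. Since $\Omega_{\PP^n}\subset\OO(-1)^{n+1}$, all non-zero subspaces of $F^{e*}\Omega_L$ have negative degree. By \eqref{eq:restriction}, the process continues down to $\Bbbk$.
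\end{proof}

\section{Subgroups of order coprime to $p$}\label{section:tame}

We now use the towers to produce invariant valuations, which play the role of fixed points.

\begin{proposition}\label{proposition:valuation}
Let $L_0\subset\ldots\subset L_s=L$ be a tower of $G$-steps of degree at most $c$. Let $Q$ be a finite normal subgroup of $G$, of order coprime to $p$, that acts trivially on $L_0$. Then there are a subgroup $G'\subset G$ and a normal subgroup $A$ of $G'$ contained in $Q$ such that:
\begin{itemize}
\item $[G:G']$ and $[Q:A]$ are bounded in terms of $c$ and $s$;
\item there is a $G'$-equivariant embedding $A\hookrightarrow\Hom(\Lambda,\Bbbk^*)$, where $\Lambda$ is a torsion-free abelian group of rational rank at most $n$ with trivial action of $G'$.
\end{itemize}
In particular, $A$ is abelian and is generated by $n$ elements.
\end{proposition}

\begin{proof}
We freely replace $G$ and $Q$ by subgroups of bounded index, keeping $Q$ normal. It suffices to find a $G$-invariant valuation $w$ of $L/\Bbbk$ such that $Q$ acts trivially on the residue field $\kappa(w)$. Indeed, $G$ acts on the ordered value group $\Lambda$ with finite orbits, hence trivially. Send $\sigma\in Q$ to the character that maps $w(f)$ to the residue of $\sigma f/f$. The kernel of this homomorphism is the ramification group. It is a $p$-group, so it is trivial.

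Start with the trivial valuation of $L_0$. Suppose that a suitable valuation $v$ of $Z=L_i$ has been found. Let $V$ and $W\subset\PP(V)$ be the space and the scheme that define the next step, and put $r=\dim W$. Use the Veronese embedding of degree $\dim V$, and twist by $(\det V)^{-1}$. We may then assume that $G$ acts semilinearly on the homogeneous coordinate ring of $W$.

Choose a $G$-stable $\OO_v$-lattice in $V$. The closure of $W$ in the corresponding projective space is flat over $\OO_v$. So its special fiber has an $r$-dimensional component $W_0$ of bounded degree. Let $w$ be a valuation of $L_{i+1}$ centered at the generic point of $W_0$.

For some elements $f_0,\ldots,f_r$ of a fixed basis of the lattice, the residues of the $f_j/f_0$, $j\ge1$, are algebraically independent over $\kappa(v)$. So $w$ extends the Gauss valuation of $Z(f_1/f_0,\ldots,f_r/f_0)$, and $L_{i+1}$ has bounded degree over this field. Thus the number of possible $w$ is bounded, and we may assume that $G$ fixes $w$. For the same reason, $\kappa(w)/\kappa(v)$ is a $G$-step of bounded degree, defined by $W_0$. Since valuations can be composed, we may assume that $Q$ acts trivially on $Z$.

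Now $Q$ acts linearly on $V$. By Theorem~\ref{theorem:LP}, its image has an abelian subgroup of bounded index, and hence a characteristic one \cite[Theorem~1.41]{Isaacs}. So we may assume that $Q$ acts diagonally and that $G$ preserves each eigenspace.

Consider the torus of transformations that are scalar on each eigenspace. The stabilizer of $W(\bar Z)$ in it is defined by equations of bounded degree, so it has boundedly many components. Let $T$ be its neutral component. This is a subtorus, and we may assume that $Q$ acts through $T(\Bbbk)$.

The characters of $T$ give a $G$-stable grading of the coordinate ring of $W$. Order the character group, and take the lowest degree of a homogeneous component. This defines a $G$-invariant valuation of $Z(V)$, and $T(\Bbbk)$ acts trivially on its residue field. This valuation has boundedly many extensions to $L_{i+1}$, each of bounded residue degree. Shrinking $G$ and $Q$ once more completes the induction.
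\end{proof}

\begin{corollary}\label{corollary:tame}
Let $X$ be a smooth projective variety over $\Bbbk$. There is a constant $J=J(X)$ such that every finite subgroup $G\subset\Bir(X)$ has the following properties.
\begin{itemize}
\item[(a)] Each subgroup $Q$ of order coprime to $p$ is generated by $J$ elements, and has a nilpotent subgroup of class at most $2$ and index at most $J$.
\item[(b)] If a $p$-subgroup $P$ normalizes such a $Q$, then $[P:C_P(Q)]\le J$.
\item[(c)] Each non-abelian composition factor of $G$ has order at most $J$ or is of Lie type in characteristic $p$.
\end{itemize}
If only finitely many translations preserve the Albanese image, the subgroup in~\textup{(a)} can be taken abelian. For $\PP^n$, the constant depends only on $n$.
\end{corollary}

\begin{proof}
A finite group acting on $\Alb(X)$ has a subgroup of bounded index that acts by translations, see \cite[\S6]{CS}. So $QP$ has a normal subgroup $G'$ of bounded index that acts by translations and preserves a tower as in Corollary~\ref{corollary:tower}.

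Put $Q'=Q\cap G'$, and let $Q_0$ be the kernel of its action on $L_0$. By Proposition~\ref{proposition:valuation}, after shrinking $G'$ we find a subgroup $A\subset Q_0$ of bounded index that is central in $G'$ and has $n$ generators. The group $Q'/Q_0$ is abelian with $2\dim\Alb(X)$ generators.

Hence $Q'/A$ has boundedly many generators and a commutator subgroup of bounded order. So its center has bounded index, and the preimage of this center proves~(a). Under the condition on the Albanese image, $A$ itself has bounded index in $Q$.

The group $P\cap G'$ acts trivially on $Q/Q'$, on $Q'/Q_0$, and on $A$. A subgroup of bounded index also acts trivially on $Q_0/A$. Since the orders are coprime, this subgroup centralizes $Q$. This proves~(b).

Finally, a tower gives a normal series of a subgroup of bounded index in $G$. Each factor is abelian, or has bounded order, or embeds into $\PGL_m(L_i)$ with bounded $m$. So (c) follows from Theorem~\ref{theorem:LP}.
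\end{proof}

\section{Arbitrary finite subgroups}\label{section:proof}

This section contains the proofs of the results stated in the introduction. We use the following standard facts about a simple group $S$ of Lie type in characteristic $p$, see \cite[Chapter~2]{GLS}.
\begin{itemize}
\item One has $|S|\le|S_p|^3$, and $|S|$ is divisible by $6$ or by $10$.
\item If the Lie rank is large, then $S$ has a large alternating subquotient.
\item Suppose that the Lie rank is bounded, and let $\Phi=\langle\phi\rangle$ be the group of field automorphisms. Then $S\Phi$ has bounded index in $\Aut(S)$. The Cartan subgroup $T\subset S$ is abelian of bounded rank and of order coprime to $p$, and $\phi$ acts on it by $t\mapsto t^p$. The ratio $|\Phi|/(1+\log_p|T|)$ is bounded.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{theorem:main}]
We may assume that $\Bbbk$ is algebraically closed and that $X$ is smooth and projective. We use only Corollary~\ref{corollary:tame}, and all bounds are in terms of its constant $J$.

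Properties (a) and (b) pass to subquotients of $G$. Indeed, a minimal subgroup mapping onto $QP$ has the kernel inside its Frattini subgroup, so it also has a normal $p$-complement. Let $G_3$ be the largest normal $p$-subgroup of $G$. Replacing $G$ by $G/G_3$, assume that $G_3=1$.

Let $F$ be the Fitting subgroup, whose order is now coprime to $p$. Let $E$ be the product of the components, that is, of the quasisimple subnormal subgroups. Then $E$ centralizes $F$, and $C_G(FE)\subset F$, see \cite[\S9A]{Isaacs}.

Each simple group in (c) has an element of bounded prime order different from $p$. By the bound on generators in (a), a subquotient that is a direct product of such groups has boundedly many factors. For the same reason, alternating subquotients and Lie ranks are bounded.

Let $S$ be a factor of $E/Z(E)$ of Lie type in characteristic $p$. Suppose that the field automorphisms of $S$ induced by $G$ form the group $\langle\phi^a\rangle$, where $a$ divides $|\Phi|$. Apply (a) and (b) to the subquotient $T\langle\phi^a\rangle$, with $j=J!$. We get $[[t^j,\phi^{aj}],\phi^{aj}]=1$, that is,
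$$
t^{j(p^{aj}-1)^2}=1\quad\text{for all }t\in T.
$$
So $\log_p|T|$ is at most a bounded multiple of $a$, and $|\Phi|/a$ is bounded. It follows that $G$ induces a group of outer automorphisms of $E$ of bounded order. In other words, $CE$ has bounded index in $G$, where $C=C_G(E)$.

A $p$-Sylow subgroup of $C$ acts faithfully on $F$, so it has bounded order by~(b). By (c), all non-abelian composition factors of $C$ then have bounded order. Let $R$ be the solvable radical of $C$. The socle of $C/R$ has bounded order, and hence so does $C/R$. Thus a Hall $p'$-subgroup of $R$ has bounded index in $C$.

By (a), the group $C$ has boundedly many generators, and it has a subgroup of bounded index that is nilpotent of class at most $2$ and of order coprime to $p$. There are boundedly many subgroups of this index. Their intersection $N$ is characteristic in $C$.

Let $E'$ be the product of the components whose simple quotients are of Lie type in characteristic $p$. The other components have bounded order. The center $Z(E')$ has order coprime to $p$, and $N$ centralizes $E'$. Hence $G_1=NE'$ and $G_2=NZ(E')$ have the required properties. The last two assertions of the theorem follow from the corresponding assertions of Corollary~\ref{corollary:tame}.
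\end{proof}

\begin{proof}[Proof of Corollary~\ref{corollary:main}]
By the Schur--Zassenhaus theorem, $G_2=G_3\rtimes Q$. The group $N=C_Q(G_3)$ is the largest normal subgroup of $G_2$ of order coprime to $p$, so it is normal in $G$. The group $Q/N$ acts faithfully and completely reducibly on the Frattini quotient of $G_3$.

By \cite{Wolf}, a nilpotent group that acts in this way on a finite vector space $V$ has order at most $|V|^2$. Hence $[G_2:N]\le|G_3|^3$. Also $|G_1/G_2|\le|(G_1/G_2)_p|^3$. Therefore $[G:N]\le J|G_p|^3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:fg}]
Let $\Bbbk$ be the base field, and let $Q\subset\Bir(X)$ be a finite group of order coprime to $p$. Then $Q\times\Aut(\bar\Bbbk/\Bbbk)$ is a group of symmetries of $L=\bar\Bbbk(X)$.

The translations of the Albanese variety induced by $Q$ are Galois invariant and have order coprime to $p$. By the Lang--N\'eron theorem, an abelian variety over a finitely generated field has only finitely many such torsion points. So the kernel of the action of $Q$ on $L_0$ has bounded index.

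Corollary~\ref{corollary:tower} and Proposition~\ref{proposition:valuation} now give a subgroup $A\subset Q$ of bounded index, with $n$ generators, and an embedding $A\hookrightarrow\Hom(\Lambda,\bar\Bbbk^*)$. The Galois group commutes with $A$. So the values of these characters are roots of unity of bounded degree over $\Bbbk$, and they have bounded order. Thus $|Q|$ is bounded.

Applying this to Sylow subgroups, we see that $|G|/|G_p|$ is bounded for all finite $G\subset\Bir(X)$. Only finitely many simple groups of Lie type in characteristic $p$ satisfy such a bound. Hence the subgroup $G_3$ of Theorem~\ref{theorem:main} has bounded index.
\end{proof}

\section{Conclusion}\label{section:conclusion}

We end with two points that are not settled here.

\medskip
\textbf{Singular varieties.}
We have not been able to remove the assumption that $X$ has a smooth model. So in dimension at least $4$, our answer to \cite[Question~14.2]{CS} for singular varieties is conditional on resolution of singularities. Resolution in positive characteristic has recently been announced in \cite{Tian}, and a proof for large $p$ is sketched in \cite{PeS}. We have neither checked nor used these works.

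\medskip
\textbf{Explicit constants.}
The proof of Proposition~\ref{proposition:step} gives no value for $c(n)$. Also, the constant in Lemma~\ref{lemma:base} depends on $X$ in an uncontrolled way. We do not know whether $J(X)$ can be bounded in terms of the dimension and the degree of a smooth projective $X$.

\end{document}
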